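\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\dd}{\mathrm{d}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\textit{Proof.} }
\newcommand{\QED}{\par\hfill Q.E.D.\par\bigskip}

\title{Toeplitz spectral functions in the forbidden region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spectral function of a Toeplitz operator on a polarized K\"ahler manifold is negligible in the classically forbidden region. We find its true size, on a collar of the energy surface whose width does not shrink, with no symmetry assumption. The hypothesis is that the symbol be the initial velocity of a smooth geodesic of K\"ahler potentials defined for both signs of time; all real analytic data satisfy it. The decay exponent is the Legendre transform of the geodesic, and it determines the limit distribution of zeros in the spectral linear series. We also decide the conjecture of Rubinstein and Zelditch that Toeplitz quantization solves the Cauchy problem for geodesics. It holds, with sharp asymptotics, as long as a smooth solution exists both forwards and backwards in time, and it is false in general.
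\end{abstract}

\section{Introduction}

Let $M$ be a connected compact complex manifold of dimension $\dd$, and $(A,h)$ a Hermitian holomorphic line bundle on $M$. Assume that its Chern connection $\nabla$ has curvature $-i\omega$, with $\omega$ K\"ahler. We integrate against $dV=\omega^{\dd}/\dd!$, and write $\Pi_k$ for the orthogonal projector onto $H^0(M,A^{\otimes k})$. A real function $f\in\mathcal C^\infty(M)$ defines the first order Toeplitz operator
$$
T_k=k\,\Pi_k\, f\,\Pi_k .
$$
Let $(e_{kj})$ be an orthonormal basis of eigensections of $T_k$, with eigenvalues $\lambda_{kj}$.

\begin{defn}
The spectral function of $T_k$ and its Laplace transform are
$$
\mathcal T_k(\lambda,x)=\sum_{\lambda_{kj}\le\lambda}|e_{kj}(x)|^2,\qquad
\mathcal K_k(\tau,x)=\sum_j e^{\tau\lambda_{kj}}\,|e_{kj}(x)|^2 .
$$
\end{defn}

Thus $\mathcal T_k(kE,\cdot)$ is the density of the non-complete linear series $V_{k,E}$ spanned by the eigensections with $\lambda_{kj}\le kE$. Paoletti \cite{p} extended the Tian--Zelditch expansion to these series. He showed that, up to $O(k^{-\infty})$, $\mathcal T_k(kE,x)$ equals $\Pi_k(x,x)$ where $f<E$ and vanishes where $f>E$, even if $|f(x)-E|$ is as small as $k^{-\xi}$ with $\xi<1/2$. The transition at the scale $k^{-1/2}$ is an error function \cite{zz2}, and spectral windows of bounded width on the energy surface are treated in \cite{bpu}.

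These results do not say how large the spectral function is in the forbidden region $f>E$. That size measures tunnelling, and it governs the Kodaira map and the zeros of $V_{k,E}$ there. It has been computed in the presence of a holomorphic symmetry: for toric data in \cite{shz}, and for circle actions in \cite{zz1} (see also \cite{rs}). For real analytic data, exponential upper bounds are proved in \cite{d}. The object of this paper is to find the size without symmetry. The answer involves the geodesic equation in the space of K\"ahler potentials \cite{se}, \cite{do}.

\begin{defn}
A \textit{geodesic} for $(h,f)$ is a family of real functions $\varphi_\tau$, smooth in $(\tau,x)$, such that every $\omega_\tau=\omega+i\partial\db\varphi_\tau$ is K\"ahler and
\begin{equation}\label{eqn:geod}
\ddot\varphi_\tau=|\partial\dot\varphi_\tau|^2_{\omega_\tau},\qquad \varphi_0=0,\qquad\dot\varphi_0=f .
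\end{equation}
Here $|\partial u|^2_{\omega_\tau}=g^{j\bar l}u_ju_{\bar l}$ if $\omega_\tau=i\,g_{j\bar l}\,dz^j\wedge d\bar z^l$. We call $(h,f)$ \textit{$a$-admissible} if it has a geodesic defined on $[-a,a]$.
\end{defn}

Real analytic data are $a$-admissible for some $a>0$, by the Cauchy--Kovalevskaya theorem. If the Hamiltonian flow of $f$ is holomorphic, then $a$ is arbitrary. Any interior point of a smooth geodesic gives admissible data, so neither analyticity nor symmetry is necessary.

Let $X$ be the Hamiltonian vector field of $f$, so that $\iota_X\omega=-df$. Let $\Xi_\tau$ be the $(1,0)$ vector field with $\iota_{\Xi_\tau}\omega_\tau=i\,\db\dot\varphi_\tau$, and let $F_\tau$ be the flow of $-\re\Xi_\tau$, with $F_0=\mathrm{id}$. This is the continuation to imaginary time of the flow of $X$. Finally, set
$$
I_E(x)=\max_{|\tau|\le a}\big(\tau E-\varphi_\tau(x)\big).
$$

\begin{thm}\label{thm:main}
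Let $(h,f)$ be $a$-admissible.
\begin{enumerate}
\item There is a constant $C$ such that, for all $E$ and $x$ and all $k\gg0$,
\begin{align*}
\mathcal T_k(kE,x)&\le C\,k^{\dd}\,e^{-kI_E(x)}&&\text{if } f(x)\ge E,\\
\Pi_k(x,x)-\mathcal T_k(kE,x)&\le C\,k^{\dd}\,e^{-kI_E(x)}&&\text{if } f(x)\le E .
\end{align*}
\item Let $E$ be a regular value of $f$, and let $x=F_\tau(p)$ with $f(p)=E$ and $-a\le\tau<0$. Then $I_E(x)=\tau E-\varphi_\tau(x)$, and
$$
\mathcal T_k(kE,x)=c_k\,\Big(\frac k{2\pi}\Big)^{\dd}\,
\frac{b_\tau(x)}{|\tau|\sqrt{2\pi k\,\ddot\varphi_\tau(x)}}\;e^{-kI_E(x)},
$$
where $0<\liminf c_k\le\limsup c_k<\infty$. If $p$ is not periodic for $X$, then $c_k\to1$. Here $b_\tau$ is the smooth positive function defined in (\ref{eqn:b}).
\end{enumerate}
\end{thm}

A few comments may be useful.

First, the points in statement 2 are those with $\dot\varphi_{-a}(x)\le E<f(x)$. They fill a collar of the energy surface which is independent of $k$. Beyond this collar we prove only the upper bound. At periodic points $c_k$ need not converge, as circle actions already show.

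Secondly, $I_E\ge c\,(f-E)^2$ for $E$ in the range of $f$. For admissible data the remainders $O(k^{-\infty})$ of \cite{p} are therefore $O\big(\exp(-c\,k^{1-2\xi})\big)$.

Thirdly, the exponent determines the zeros of the linear series. Define $u_E=-I_E$ where $f\ge E$, and $u_E=0$ elsewhere.

\begin{cor}\label{cor:zeros}
Let $(h,f)$ be $a$-admissible, let $E\in f(M)$ be a regular value, and let $s_k\in V_{k,E}$ be standard Gaussian random sections. On the open neighborhood $\{\dot\varphi_{-a}<E\}$ of $\{f\le E\}$, almost surely
$$
\frac{2\pi}{k}\,[s_k=0]\longrightarrow\omega+i\partial\db u_E
$$
as currents. The limit has no mass on $\{f=E\}$. At a point $F_\tau(p)$ of the collar it is the form
$\omega_\tau-i\,\partial\dot\varphi_\tau\wedge\db\dot\varphi_\tau/\ddot\varphi_\tau$, which has rank $\dd-1$ and kernel spanned by $\Xi_\tau$.
\end{cor}

Theorem \ref{thm:main} rests on a description of the propagator in imaginary time. Write $dV_\tau=\omega_\tau^{\dd}/\dd!$.

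\begin{thm}\label{thm:heat}
Let $(h,f)$ be $a$-admissible. As $k\to+\infty$, uniformly in $|\tau|\le a$, $s\in H^0(M,A^{\otimes k})$ and $x\in M$,
\begin{gather}
\int_M\big|e^{\tau T_k/2}s\big|^2\,e^{-k\varphi_\tau}\,b_\tau^{-1}\,dV_\tau=\big(1+O(k^{-1/2})\big)\,\|s\|^2,\label{eqn:norm}\\
\mathcal K_k(\tau,x)=\Big(\frac k{2\pi}\Big)^{\dd}e^{k\varphi_\tau(x)}\,\big(b_\tau(x)+O(k^{-1/2})\big).\label{eqn:heat}
\end{gather}
\end{thm}

Rubinstein and Zelditch \cite{rz} introduced the quantum potential
$$
\varphi^\infty(\tau,x)=\lim_{l\to\infty}\Big(\sup_{k\ge l}\frac1k\log\mathcal K_k(\tau,x)\Big)^*,
$$
where $*$ is upper semicontinuous regularization. They conjectured that it solves (\ref{eqn:geod}) for as long as a solution exists, and they proved this for toric data. Deleporte and Zelditch \cite{dz} proved it for real analytic data and short times, by analytic microlocal methods. In that range the exponent in Theorem \ref{thm:main} could also be extracted from their work by a large deviation argument. Theorem \ref{thm:heat} proves the conjecture for smooth data, on every symmetric interval on which a smooth solution exists. Existence backwards in time cannot be dropped.

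\begin{thm}\label{thm:counter}
There are a smooth positively curved metric $h$ on $\mathcal O_{\mathbb P^1}(1)$ and a smooth function $f$ which have a geodesic on $[-4,+\infty)$, and for which $\varphi^\infty$ is not a solution on $[0,20]$. It is not even a weak solution of the associated homogeneous Monge--Amp\`ere equation.
\end{thm}

The proof of Theorem \ref{thm:heat} uses no analytic microlocal calculus. It starts from an exact identity, Lemma \ref{lem:pairing}, which pairs the polarizations at times $\tau$ and $-\tau$ and converts an exponentially large conjugation into a bounded one. Several ingredients are borrowed. Geodesics are viewed as complexified Hamiltonian flows in \cite{se}, \cite{do}, and such flows are lifted to sections in \cite{kmn}. Lemma \ref{lem:parts} is a variant of Tuynman's formula \cite{tu}. The second order operator in Lemma \ref{lem:hitchin} is the leading part of Hitchin's connection \cite{hi}. Lemma \ref{lem:angle} can also be obtained from the calculus of \cite{ch}. The passage to Theorem \ref{thm:main} follows the tilting method of Bahadur and Rao \cite{br}. The geodesics in Theorem \ref{thm:counter} come from prescribed holomorphic discs, in the spirit of \cite{rwn}.

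\section{Preliminaries}

Until Section \ref{sec:counter}, $(h,f)$ is $a$-admissible and $\sigma,\tau\in[-a,a]$. We drop $k$ from the notation where possible. The product $\langle\cdot,\cdot\rangle$ is that of $L^2(M,A^{\otimes k})$, linear in the first slot. On sections of $A^{\otimes k}$,
\begin{equation}\label{eqn:curv}
[\nabla_Y,\nabla_Z]=\nabla_{[Y,Z]}-ik\,\omega(Y,Z).
\end{equation}
The Kostant--Souriau operator
$$
D=kf-i\nabla_X
$$
is symmetric. It commutes with multiplication by $f$, because $Xf=0$.

Let $J_\tau$ be the pull-back by $F_\tau$ of the complex structure of $M$, with tangent bundles $T^{1,0}_\tau$ and $T^{0,1}_\tau$. Let $H_\tau$ be the space of smooth sections $u$ of $A^{\otimes k}$ with $\nabla_Yu=0$ for all $Y\in T^{0,1}_\tau$, and let $P_\tau$ be the orthogonal projector onto $H_\tau$. Thus $H_0=H^0(M,A^{\otimes k})$.

\begin{lem}\label{lem:lift}
We have $F_\tau^*\omega_\tau=\omega$ and $\dot\varphi_\tau\circ F_\tau=f$. There are linear isomorphisms $U_\tau:H_0\to H_\tau$, smooth in $\tau$ and with $U_0=\mathrm{id}$, such that
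$$
|U_\tau s|^2=\big(|s|^2e^{-k\varphi_\tau}\big)\circ F_\tau,\qquad \partial_\tau U_\tau s=-\tfrac12\,D\,U_\tau s .
$$
\end{lem}

\pf Pull $(A,h)$ back to $M\times[-a,a]$ and give it the unitary connection $\widehat\nabla=\nabla+\frac12(\db-\partial)\varphi_\tau$, where $\partial$ and $\db$ act along $M$. Its curvature is
$$
R=-i\omega_\tau+\tfrac12\,d\tau\wedge(\db-\partial)\dot\varphi_\tau .
$$
Let $N=\partial_\tau-\re\Xi_\tau$. We have $\iota_{\re\Xi_\tau}\omega_\tau=\frac i2(\db-\partial)\dot\varphi_\tau$ and $\Xi_\tau\dot\varphi_\tau=\overline\Xi_\tau\dot\varphi_\tau=|\partial\dot\varphi_\tau|^2$. Hence $\iota_NR=0$, and $N\dot\varphi=0$ by (\ref{eqn:geod}).

Parallel transport along $N$ therefore lifts $F_\tau$ to a unitary isomorphism which takes $\nabla$ to $\widehat\nabla|_{M\times\{\tau\}}$. This gives the first two claims. They imply that $F_\tau$ takes $X$ to $X_\tau=i(\Xi_\tau-\overline\Xi_\tau)$, the Hamiltonian field of $\dot\varphi_\tau$ for $\omega_\tau$.

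The sections on $M\times\{\tau\}$ killed by $\widehat\nabla^{0,1}$ are exactly the $\hat s=s\,e^{-k\varphi_\tau/2}$ with $s\in H_0$. Define $U_\tau s$ to be the pull-back of $\hat s$. Then $\partial_\tau U_\tau s$ is the pull-back of
$$
\widehat\nabla_N\hat s=-\tfrac12\big(k\dot\varphi_\tau+\widehat\nabla_{\Xi_\tau}\big)\hat s
=-\tfrac12\big(k\dot\varphi_\tau-i\widehat\nabla_{X_\tau}\big)\hat s .
$$
\QED

The next identity is the reason why both signs of time are needed.

\begin{lem}\label{lem:pairing}
Let $T^\tau=U_\tau T_kU_\tau^{-1}:H_\tau\to H_\tau$. Then
$$
\langle T^\tau u,u'\rangle=k\,\langle fu,u'\rangle\qquad(u\in H_\tau,\ u'\in H_{-\tau}).
$$
\end{lem}

\pf Let $g=1$ or $g=f$. For $s,s'\in H_0$,
$$
\partial_\tau\langle g\,U_\tau s,U_{-\tau}s'\rangle=\tfrac12\langle[D,g]\,U_\tau s,U_{-\tau}s'\rangle=0 .
$$
Hence
$\langle U_\tau T_ks,U_{-\tau}s'\rangle=\langle T_ks,s'\rangle=k\langle fs,s'\rangle=k\langle f\,U_\tau s,U_{-\tau}s'\rangle$.
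\QED

The $(M,\omega,J_\tau)$ form a smooth compact family of polarized K\"ahler manifolds. The following standard estimates (see \cite{mm}) hold uniformly in $\tau$, for $k\gg0$.
\begin{enumerate}
\item[(E1)] Cauchy estimates: $\|\nabla u\|\le Ck^{1/2}\|u\|$ and $\|\nabla^2u\|\le Ck\|u\|$ for $u\in H_\tau$.
\item[(E2)] H\"ormander's estimate: $\|(1-P_\tau)w\|\le Ck^{-1/2}\|\nabla^{0,1}w\|$ for smooth $w$, where the type refers to $J_\tau$.
\item[(E3)] Let $v_p\in H_\tau$ be the coherent state at $p$, so that $|u(p)|=|\langle u,v_p\rangle|$ on $H_\tau$. Then $\|v_p\|^2=(k/2\pi)^{\dd}(1+O(k^{-1}))$. For smooth $g$, the off-diagonal decay of the Szeg\"o kernel gives $\|(g-g(p))v_p\|\le Ck^{-1/2}\|v_p\|$.
\end{enumerate}

Below, $O(k^r)$ denotes an operator of norm at most $Ck^r$, a section of norm at most $Ck^r\|u\|$, or a number bounded by $Ck^r\|u\|\|u'\|$, as appropriate. The constants are uniform in $\sigma$ and $\tau$, and in auxiliary functions and vector fields that depend smoothly on them. By (E2),
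\begin{equation}\label{eqn:hankel}
(1-P_\tau)\,g\,u=O(k^{-1/2})\qquad(u\in H_\tau,\ g\in\mathcal C^\infty(M)).
\end{equation}

\section{Proof of Theorem \ref{thm:heat}}

The Hermitian form $-i\omega(Z,\overline Z)$ is negative on $T^{0,1}_\tau$ and positive on $T^{1,0}_\sigma$, so these bundles are complementary. Given $\tau$ and $\sigma$, we split each complex vector field as
$$
Z=Z^-+Z^+,\qquad Z^-\in T^{0,1}_\tau,\quad Z^+\in T^{1,0}_\sigma .
$$

\begin{lem}\label{lem:parts}
If $u\in H_\tau$, $u'\in H_\sigma$, and $Z,Z'$ are complex vector fields, then
\begin{align*}
\langle\nabla_Zu,u'\rangle&=-\langle(\dv Z^+)\,u,u'\rangle,\\
\langle\nabla_Z\nabla_{Z'}u,u'\rangle&=-ik\,\langle\omega(Z^-,Z')\,u,u'\rangle+O(k^{1/2}).
\end{align*}
\end{lem}

\pf The conjugate of $Z^+$ kills $u'$, so $\langle\nabla_{Z^+}w,u'\rangle=-\langle(\dv Z^+)w,u'\rangle$ for every smooth $w$. Since $\nabla_{Z^-}u=0$, the first formula follows. For the second, take $w=\nabla_{Z'}u$, and use (E1) together with
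$\nabla_{Z^-}\nabla_{Z'}u=\nabla_{[Z^-,Z']}u-ik\,\omega(Z^-,Z')u$.
\QED

\begin{lem}\label{lem:hitchin}
We have $(1-P_\tau)Du=O(1)$ for $u\in H_\tau$. There are functions $c_{\tau,\sigma}$ on $M$, independent of $k$ and smooth in all variables, with $c_{\tau,\tau}=0$ and
\begin{equation}\label{eqn:c}
\langle g\,(1-P_\tau)Du,u'\rangle=\langle g\,c_{\tau,\sigma}\,u,u'\rangle+O(k^{-1/2})
\end{equation}
for $u\in H_\tau$, $u'\in H_\sigma$ and smooth $g$.
\end{lem}

\pf Let $Y,Y'$ be sections of $T^{0,1}_\tau$. By (\ref{eqn:curv}) and $\omega(Y,X)=Yf$,
$$
\nabla_YDu=i\nabla_{\mu(Y)}u,
$$
where $\mu(Y)$ is the $T^{1,0}_\tau$ component of $[X,Y]$. The map $\mu$ is tensorial. Differentiating $\omega(Y,Y')=0$ along the symplectic field $X$ shows that $\omega(\mu(Y),Y')$ is symmetric in $Y,Y'$.

Now $\omega$ is a perfect pairing between $T^{0,1}_\tau$ and $T^{1,0}_\tau$. Using a partition of unity, we can therefore find finitely many sections $Z_l,Z'_l$ of $T^{1,0}_\tau$, smooth in $\tau$, such that
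$$
\mu(Y)=-\sum_l\big(\omega(Y,Z_l)\,Z'_l+\omega(Y,Z'_l)\,Z_l\big).
$$
Set $B=k^{-1}\sum_l\nabla_{Z_l}\nabla_{Z'_l}$, so that $Bu=O(1)$ by (E1). Move $\nabla_Y$ to the right by (\ref{eqn:curv}). Again by (E1),
$$
\nabla_Y\nabla_Z\nabla_{Z'}u=-ik\big(\omega(Y,Z)\nabla_{Z'}u+\omega(Y,Z')\nabla_Zu\big)+O(k).
$$
Thus $\nabla_Y(D-B)u=O(1)$, and (E2) gives $(1-P_\tau)(D-B)u=O(k^{-1/2})$. Lemma \ref{lem:parts} with $\sigma=\tau$, where $Z_l^-=0$, gives $P_\tau Bu=O(k^{-1/2})$. Therefore
$$
(1-P_\tau)Du=Bu+O(k^{-1/2}).
$$
Applying Lemma \ref{lem:parts} to the pairs $gZ_l,Z'_l$ we obtain (\ref{eqn:c}), with
\begin{equation}\label{eqn:cdef}
c_{\tau,\sigma}=-i\sum_l\omega(Z_l^-,Z'_l).
\end{equation}
\QED

\begin{lem}\label{lem:angle}
For $k\gg0$ we have $\|u\|\le C\,\|P_\sigma u\|$ for all $u\in H_\tau$.
\end{lem}

\pf Fix $\sigma$. Define $\Gamma_\tau:H_\sigma\to H_\tau$ by
$$
\partial_\tau\Gamma_\tau=-\tfrac12(1-P_\tau)D\,\Gamma_\tau,\qquad\Gamma_\sigma=\mathrm{id}.
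$$
By Lemma \ref{lem:lift}, this is a finite dimensional linear differential equation for $U_\tau^{-1}\Gamma_\tau$. The solution is unitary, since its derivative is orthogonal to $H_\tau$.

Let $g_\tau=\exp\big(\frac12\int_\sigma^\tau c_{r,\sigma}\,dr\big)$. For $u,u'\in H_\sigma$, (\ref{eqn:c}) gives
$\partial_\tau\langle g_\tau\Gamma_\tau u,u'\rangle=O(k^{-1/2})$. Integrating and using (\ref{eqn:hankel}),
$$
P_\sigma\,\big(P_\tau\,g_\tau\,\Gamma_\tau\big)=\mathrm{id}_{H_\sigma}+O(k^{-1/2}).
$$
So $P_\sigma:H_\tau\to H_\sigma$ has a uniformly bounded right inverse. The two spaces have the same dimension, and the claim follows.
\QED

We can now identify $T^\tau$. Use the splitting with $\sigma=-\tau$ and (\ref{eqn:cdef}) to define
\begin{equation}\label{eqn:b}
\gamma_\tau=c_{\tau,-\tau}-i\dv X^+,\qquad
m_\tau=\exp\Big(-\int_0^\tau\re\gamma_r\,dr\Big),\qquad
b_\tau=\frac1{m_\tau}\circ F_\tau^{-1}.
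\end{equation}

\begin{prop}\label{prop:toeplitz}
On $H_\tau$ we have $T^\tau=P_\tau(D+\gamma_\tau)P_\tau+O(k^{-1/2})$.
\end{prop}

\pf Let $u\in H_\tau$ and $u'\in H_{-\tau}$. By Lemmata \ref{lem:pairing}, \ref{lem:parts} and \ref{lem:hitchin}, and by (\ref{eqn:hankel}),
\begin{align*}
\langle T^\tau u,u'\rangle&=\langle P_\tau Du,u'\rangle+\langle(1-P_\tau)Du,u'\rangle+i\langle\nabla_Xu,u'\rangle\\
&=\langle P_\tau(D+\gamma_\tau)u,u'\rangle+O(k^{-1/2}).
\end{align*}
Hence $P_{-\tau}\big(T^\tau u-P_\tau(D+\gamma_\tau)u\big)=O(k^{-1/2})$. The section in brackets belongs to $H_\tau$, so Lemma \ref{lem:angle} applies.
\QED

Set $W_\tau=U_\tau e^{\tau T_k/2}$ and $u=W_\tau s$. Then $\partial_\tau u=\frac12(T^\tau-D)u$. By Proposition \ref{prop:toeplitz} and (\ref{eqn:hankel}),
$$
(T^\tau-D)u=\gamma_\tau u-(1-P_\tau)Du+O(k^{-1/2}).
$$
Using (\ref{eqn:c}) with $\sigma=\tau$, we find
$$
\partial_\tau\langle m_\tau u,u\rangle=\langle(\dot m_\tau+m_\tau\re\gamma_\tau)u,u\rangle+O(k^{-1/2})\|u\|^2=O(k^{-1/2})\|u\|^2 .
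$$
By Gronwall's lemma, $\langle m_\tau W_\tau s,W_\tau s\rangle=(1+O(k^{-1/2}))\|s\|^2$. In view of Lemma \ref{lem:lift}, this is (\ref{eqn:norm}).

Next let $G=P_\tau m_\tau^{1/2}P_\tau$, a positive operator on $H_\tau$ with bounded inverse, and let $\widetilde W=GW_\tau$. By (\ref{eqn:norm}) and (\ref{eqn:hankel}), all singular values of $\widetilde W$ are $1+O(k^{-1/2})$. If $x=F_\tau(p)$, then Lemma \ref{lem:lift} and (E3) give
\begin{gather}
e^{\tau\lambda_{kj}}|e_{kj}(x)|^2=e^{k\varphi_\tau(x)}\,|\langle e_{kj},W_\tau^*v_p\rangle|^2,\label{eqn:tilt}\\
W_\tau^*v_p=\widetilde W^*G^{-1}v_p=b_\tau(x)^{1/2}\,\widetilde W^*v_p+O\big(k^{-1/2}\|v_p\|\big).\label{eqn:coh}
\end{gather}
Summing (\ref{eqn:tilt}) over $j$ yields (\ref{eqn:heat}).
\QED

\begin{rem}
One may add to $T_k$ a term $\Pi_kg\Pi_k$, with $g$ real, provided that $\partial_\tau g_\tau=\frac i2Xg_\tau$, $g_0=g$ has a smooth solution on $[-a,a]$. For analytic data and analytic $g$ this holds if $a$ is small. Lemma \ref{lem:pairing} then holds with $kf+g_\tau$ in place of $kf$, and all the proofs go through with $\gamma_\tau+g_\tau$ in place of $\gamma_\tau$.
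\end{rem}

\section{Proof of Theorem \ref{thm:main}}

The function $\tau E-\varphi_\tau(x)$ is concave in $\tau$, with slope $E-f(x)$ at $0$. If $f(x)\ge E$, its maximum is attained at some $\tau\le0$, and then
$\mathcal T_k(kE,x)\le e^{-k\tau E}\mathcal K_k(\tau,x)$. Now (\ref{eqn:heat}) gives the first bound in statement 1. The second follows in the same way with $\tau\ge0$.

Fix $E$, $p$, $\tau$ and $x$ as in statement 2. By Lemma \ref{lem:lift}, $\dot\varphi_\tau(x)=E$, so $I_E(x)=\tau E-\varphi_\tau(x)$. Moreover $\ddot\varphi_\tau(x)>0$ is the value at $p$ of $|\partial f|^2$, computed for $(\omega,J_\tau)$. Define
$$
\mu_k=\sum_j|\langle e_{kj},W_\tau^*v_p\rangle|^2\,\delta_{\lambda_{kj}-kE},\qquad
n_k=\Big(\frac k{2\pi}\Big)^{\dd}\big(2\pi k\,\ddot\varphi_\tau(x)\big)^{-1/2}.
$$
By (\ref{eqn:tilt}),
\begin{equation}\label{eqn:laplace}
\mathcal T_k(kE,x)=e^{-kI_E(x)}\int_{(-\infty,0]}e^{|\tau|\lambda}\,d\mu_k(\lambda).
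\end{equation}
We shall compare $\mu_k$ with the spectral measure of a self-adjoint Toeplitz operator for $J_\tau$. For that operator, $p$ lies on the energy surface.

\begin{lem}\label{lem:selfadjoint}
Let $\widetilde T=\widetilde WT_k\widetilde W^{-1}$. There is a real smooth function $q$, independent of $k$, such that $\widetilde T=S+O(k^{-1/2})$ with $S=P_\tau(kf+q)P_\tau$.
\end{lem}

\pf By Lemma \ref{lem:hitchin} and (\ref{eqn:hankel}), $P_\tau m_\tau^{1/2}(1-P_\tau)DP_\tau=O(k^{-1/2})$, and the same holds for the adjoint. Hence
$$
[G,P_\tau DP_\tau]=P_\tau\,\big(iXm_\tau^{1/2}\big)\,P_\tau+O(k^{-1/2}).
$$
Since $\widetilde T=GT^\tau G^{-1}$, Proposition \ref{prop:toeplitz} and (\ref{eqn:hankel}) give
$$
\widetilde T=P_\tau(D+\gamma')P_\tau+O(k^{-1/2}),\qquad\gamma'=\gamma_\tau+\tfrac i2X\log m_\tau .
$$
By Lemma \ref{lem:parts}, $P_\tau DP_\tau=P_\tau(kf+i\dv X^{1,0})P_\tau$, and $i\dv X^{1,0}$ is real because $\dv X=0$. It remains to see that $g=\im\gamma'$ vanishes.

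Let $p'\in M$ and $u_t=e^{it\widetilde T}v_{p'}/\|v_{p'}\|$. Since $\widetilde W$ is almost unitary, $\|u_t\|^2=1+O(k^{-1/2})$ for all real $t$. Also
$$
\partial_t\|u_t\|^2=-2\langle gu_t,u_t\rangle+O(k^{-1/2}),\qquad\partial_t\langle gu_t,u_t\rangle=O(1).
$$
The second estimate holds because $(\widetilde T-D)u_t=O(1)$ and $[D,g]=-iXg$. By (E3), $\langle gu_0,u_0\rangle\to g(p')$. Integrating and letting $k\to\infty$, we get $t\,g(p')=O(t^2)$. Thus $g(p')=0$.
\QED

Let $\nu_k$ be the spectral measure of $S-kE$ at the vector $v_p$. We use the smoothed pointwise Weyl law of \cite{bpu}; see \cite{clf} for a statement with general subprincipal symbol. Applied to $S$ at the regular value $E$, it reads as follows. If $\widehat\chi\in\mathcal C^\infty_0(\mathbb R)$, and the support of $\widehat\chi$ contains no non-zero period of $p$, then
\begin{equation}\label{eqn:weyl}
\lim_{k\to\infty}n_k^{-1}\int\chi\,d\nu_k=\int\chi\,d\lambda .
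\end{equation}

The group $e^{it\widetilde T^*}$ is uniformly bounded, so Duhamel's formula gives $e^{it\widetilde T^*}-e^{itS}=O(|t|k^{-1/2})$. Furthermore $e^{itT_k}\widetilde W^*=\widetilde W^*e^{it\widetilde T^*}$, and $\int|\chi|^2d\mu_k=\|\chi(T_k-kE)W_\tau^*v_p\|^2$. By Fourier inversion and (\ref{eqn:coh}),
\begin{equation}\label{eqn:compare}
\Big(\int|\chi|^2d\mu_k\Big)^{1/2}=\Big(b_\tau(x)\int|\chi|^2d\nu_k\Big)^{1/2}+O\big(k^{-1/4}n_k^{1/2}\big).
\end{equation}
Here we used $k^{-1}\|v_p\|^2=O(k^{-1/2}n_k)$. The constant depends on $\chi$ only through $\int(1+|t|)|\widehat\chi|\,dt$, so it does not change when $\chi$ is translated.

Choose $\delta>0$ smaller than every positive period of $p$. Choose $\chi_0$ with $\widehat\chi_0\in\mathcal C^\infty_0(-\delta/2,\delta/2)$ and $|\chi_0|\ge1$ on $[0,1]$. By (\ref{eqn:weyl}) and the Banach--Steinhaus theorem, the functionals $\widehat\chi\mapsto n_k^{-1}\int\chi\,d\nu_k$, on smooth functions supported in $[-\delta,\delta]$, are bounded by a common $\mathcal C^r$ norm. Apply this to $|\chi_0(\cdot-y)|^2$ and use (\ref{eqn:compare}). We obtain
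\begin{equation}\label{eqn:tempered}
\mu_k([y,y+1])\le C\,(1+|y|)^r\,n_k\qquad(y\in\mathbb R).
\end{equation}
With (\ref{eqn:laplace}), this proves $\limsup c_k<\infty$.

By (\ref{eqn:tempered}), every subsequence of $\mu_k/(b_\tau(x)n_k)$ has a further subsequence converging to a measure $\mu$, against all continuous rapidly decreasing functions. By (\ref{eqn:weyl}) and (\ref{eqn:compare}),
\begin{equation}\label{eqn:limit}
\int|\chi|^2\,d\mu=\int|\chi|^2\,d\lambda\qquad\text{if }\ \widehat\chi\in\mathcal C^\infty_0(-\delta/2,\delta/2).
\end{equation}
Using the translates of $\chi_0$, we see that $\mu([y,y+1])$ is bounded. If $\mu((-\infty,0))$ were zero, then $\int|\chi_0(\lambda-y)|^2d\mu$ would tend to $0$ as $y\to-\infty$, contradicting (\ref{eqn:limit}). So every limit $\mu$ charges $(-\infty,0)$, and (\ref{eqn:laplace}) gives $\liminf c_k>0$.

If $p$ is not periodic, then $\delta$ is arbitrary. Polarize (\ref{eqn:limit}), and let the second factor tend to $1$ by dilation. We get $\int\chi\,d\mu=\int\chi\,d\lambda$ whenever $\widehat\chi\in\mathcal C_0^\infty(\mathbb R)$, so $\mu$ is Lebesgue measure. The integral in (\ref{eqn:laplace}) is then asymptotic to $b_\tau(x)n_k/|\tau|$, which means that $c_k\to1$.
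\QED

\section{Proof of Corollary \ref{cor:zeros}}

Let $O=\{\dot\varphi_{-a}<E\}$. If $\dot\varphi_\tau(x)=E$, then $f(F_\tau^{-1}(x))=E$ by Lemma \ref{lem:lift}, and so $\ddot\varphi_\tau(x)>0$. It follows that $O\supset\{f\le E\}$. It also follows that on $O\cap\{f\ge E\}$ the equation $\dot\varphi_\tau(x)=E$ has a unique solution $\tau(x)$, which is smooth.

By Theorem \ref{thm:main}, $k^{-1}\log\mathcal T_k(kE,\cdot)\to u_E$ pointwise on $O\setminus\{f=E\}$. These functions are $\omega$-plurisubharmonic and uniformly bounded above, so by compactness they converge in $L^1(O)$.

Off the base locus of $V_{k,E}$, the ratio $|s_k(x)|^2/\mathcal T_k(kE,x)$ is the squared modulus of a standard complex Gaussian variable. Therefore
$$
\sum_k\mathbb E\int_M\Big(\frac1k\log\frac{|s_k|^2}{\mathcal T_k(kE,\cdot)}\Big)^2dV<\infty .
$$
Thus $k^{-1}\log|s_k|^2\to u_E$ in $L^1(O)$ almost surely. The Poincar\'e--Lelong formula gives the convergence of the currents.

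On the collar, $u_E=\varphi_{\tau(x)}-\tau(x)E$ and $\partial\tau=-\partial\dot\varphi_\tau/\ddot\varphi_\tau$. This gives the stated form, and (\ref{eqn:geod}) gives its rank and kernel. Finally $u_E$ vanishes to second order on $\{f=E\}$, so it is $\mathcal C^{1,1}$ there, and the limit has no mass on this hypersurface.
\QED

\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}

We identify sections of $\mathcal O_{\mathbb P^1}(k)$ with polynomials of degree at most $k$ in $z$. Set
$$
y=\log|z|^2,\qquad\theta=\arg z,\qquad t=\frac{|z|^2}{1+|z|^2},\qquad\rho=t'=t(1-t),
$$
where primes denote $y$-derivatives. The Fubini--Study form is $\omega_{FS}=\rho\,dy\wedge d\theta$, and $i\partial\db u=(u''+\frac14u_{\theta\theta})\,dy\wedge d\theta$.

Let $\Delta_j=(1-2^{1-j},1-2^{-j})$ for $j\ge1$. Given positive integers $k_j$ and real functions $\chi_j\in\mathcal C_0^\infty(\Delta_j)$, define
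\begin{equation}\label{eqn:Phi}
\Phi_\tau(z)=e^{-\tau/2}\,z\,\exp\Big(\sum_j\chi_j(y)\,e^{k_j(i\theta-\tau/2)}\Big)\qquad(\tau\ge-4).
\end{equation}
The $j$-th summand will have $\mathcal C^{j+3}$ norm, in $(\tau,y,\theta)$, at most $\epsilon_j$, where the $\epsilon_j$ are as small as we please. Then $\Phi_\tau$ is a smooth family of orientation preserving diffeomorphisms of $\mathbb P^1$.

Put $\omega_\tau=(\Phi_\tau)_*\omega_{FS}$ and $f_\tau=t\circ\Phi_\tau^{-1}$. The field $\partial_\theta$ is the Hamiltonian field of $t$, and $\partial_\tau\Phi_\tau=\frac i2\partial_\theta\Phi_\tau$. So the velocity field of $\Phi_\tau$ is $-\re\Xi_\tau$, where $\iota_{\Xi_\tau}\omega_\tau=i\db f_\tau$. It follows that $\dot\omega_\tau=i\partial\db f_\tau$ and $\dot f_\tau=|\partial f_\tau|^2_{\omega_\tau}$. Hence $\varphi_\tau=\int_0^\tau f_r\,dr$ is a geodesic on $[-4,+\infty)$ for $\omega=\omega_0$ and $f=f_0$. Note that $0\le f\le1$, that $f$ vanishes only at $0$, that $f(\infty)=1$, and that $\varphi_\tau(0)=0$ for all $\tau$.

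The form $\omega$ comes from the metric $h=(1+|z|^2)^{-1}e^{-u}$, where
$$
u(z)=\frac1{2\pi}\int\log\frac{|z-\Phi_0(\xi)|^2}{|z-\xi|^2}\;\omega_{FS}(\xi).
$$
The function $u$ is harmonic on the unit disc, and $|u|\le1$ if the $\epsilon_j$ are small. On each circle $y=\mathrm{const}$, $\Phi_0$ is the boundary value of a holomorphic function on the disc which vanishes at the center. The mean value property then shows that, if $\chi_i=0$ for $i\ge j$, we have $u=0$ on $\{y\ge\inf\Delta_j\}$.

\begin{lem}\label{lem:step}
Suppose that $\chi_i=0$ for $i\ge j$. Let $|x|\le1/10$ and $\epsilon_j>0$. For every sufficiently large $k$ there is $\chi_j$ such that, with $k_j=k$, the $j$-th summand in (\ref{eqn:Phi}) has norm at most $\epsilon_j$, and the new data satisfy $\mathcal K_k(20,x)>e^k$.
\end{lem}

\pf Norms, the operator $T=T_k$, and coherent states refer to the old data unless they carry an index $\eta$. In this proof coherent states are normalized to have norm one. Note that $0\le T\le k$.

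\textit{Step 1: a perturbation coupling the two poles.}
Fix $\zeta\in\mathcal C_0^\infty(\Delta_j)$ with $\int\zeta\rho\,dy=1$, and put
$$
Q=\rho^{k/2},\qquad w=\frac{\zeta'}{\rho Q},\qquad\chi=\frac{kw/2-w'}{2\rho},\qquad\chi_j=\eta\,\chi\quad(0\le\eta\le e^{-4k}).
$$
Since $\rho>1/6$ on $\Delta_j$, any fixed $\mathcal C^r$ norm of $\chi e^{ik\theta}$ is at most $e^{0.9k}$ for large $k$. So the new summand has norm at most $e^{-k}$ on $\tau\ge-4$.

At $\eta=0$, the variation of $\Phi_0$ is $\delta y=2\chi\cos k\theta$, $\delta\theta=\chi\sin k\theta$. The resulting variations of the data are
$$
\delta f=\Big(w'-\frac k2w\Big)\cos k\theta,\qquad
\delta\omega=\Big(w''-\frac{k^2}4w\Big)\cos k\theta\;dy\wedge d\theta,\qquad
\delta u=w\cos k\theta .
$$
Define operators $N_\eta$ and $L_\eta$ by $\langle s,s'\rangle_\eta=\langle N_\eta s,s'\rangle$ and $k\langle f_\eta s,s'\rangle_\eta=\langle L_\eta s,s'\rangle$, where $f_\eta$ is the new symbol. The new Toeplitz operator is $T_\eta=N_\eta^{-1}L_\eta$. Relative to the old density $h^k\omega$, the densities of these two forms have first and second $\eta$-derivatives bounded by $e^k$ and $e^{2k}$ respectively. The same bounds hold for the derivatives of $N_\eta$ and $L_\eta$.

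The old data are rotation invariant on the support of the first variations, and these have frequency $k$. So the first variations of the two forms vanish on every pair of monomials other than $\{1,z^k\}$. On this pair we use $|z|^k(1+|z|^2)^{-k}=Q$, together with
$$
Q'=k\big(\tfrac12-t\big)Q,\qquad Q''=\big(\tfrac14k^2-k(k+1)\rho\big)Q .
$$
Integrating by parts, the two variations are
$$
\pi\int Q\Big(w''-\frac{k^2}4w-k\rho w\Big)dy=-\pi k(k+2)\int\rho\,Q\,w\,dy=0
$$
and
\begin{multline*}
\pi k\int\Big[tQ\Big(w''-\frac{k^2}4w-k\rho w\Big)+\rho Q\Big(w'-\frac k2w\Big)\Big]dy\\
=-\pi k^2(k+3)\int t\rho\,Q\,w\,dy=\pi k^2(k+3).
\end{multline*}
The constant and leading coefficients of a polynomial are represented by multiples of the coherent states $v_0$ and $v_\infty$. By (E3) and $|u|\le1$, these multiples have norms at least $e^{-k/2}$ and $1$. We conclude that
\begin{equation}\label{eqn:pert}
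N_\eta=1+O(\eta^2e^{2k}),\qquad T_\eta=T+\eta R+O(k\eta^2e^{2k}),
\end{equation}
where $\|R\|\le e^k$ and, for suitable phases of $v_0$ and $v_\infty$,
$$
R=\alpha\,\big(\langle\cdot,v_0\rangle v_\infty+\langle\cdot,v_\infty\rangle v_0\big),\qquad\alpha\ge e^{-k/2}.
$$

\textit{Step 2: $v_0$ is almost an eigenvector.}
On the unit disc write $u=2\re q$ with $q$ holomorphic. Let $\kappa\ge0$ be a radial cut-off supported in the disc and equal to $1$ for $|z|\le1/2$. Let $w_0=\kappa e^{kq}/\|\kappa e^{kq}\|$. On the disc $\omega=\omega_{FS}$, $f=t$ and $|e^{kq}|^2_{h^k}=(1+|z|^2)^{-k}$. By the mean value property, both $\Pi_kw_0$ and $\Pi_k(fw_0)$ are multiples of $v_0$.

By (E2), $\|w_0-\Pi_kw_0\|$ is at most a power of $k$ times $(4/5)^{k/2}$. Moreover $w_0-\Pi_kw_0$ is holomorphic near $x$ and near $\infty$, so it satisfies a pointwise bound of the same form there. Since $\frac12\log\frac54>\frac1{10}$, for some $\lambda\in[0,k]$ and large $k$ we have
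$$
\|Tv_0-\lambda v_0\|\le e^{-k/10},\qquad|\langle v_0,v_\infty\rangle|\le e^{-k/10},\qquad|\langle v_x,v_0\rangle|\ge e^{-k/100}.
$$
In particular, $e^{rT}v_0=e^{r\lambda}v_0+O(e^{rk-k/10})$ for $0\le r\le10$.

\textit{Step 3: the effect on the propagator.}
By Step 2,
\begin{multline*}
\frac1\alpha\int_0^{10}\langle e^{rT}R\,e^{(10-r)T}v_x,v_\infty\rangle\,dr\\
=\langle v_x,v_0\rangle\int_0^{10}e^{(10-r)\lambda}\,\langle e^{rT}v_\infty,v_\infty\rangle\,dr+O\big(e^{10k-k/10}\big).
\end{multline*}
Since $f(\infty)=1$, Jensen's inequality and (E3) give $\langle e^{rT}v_\infty,v_\infty\rangle\ge e^{r(k-o(k))}$. So the left hand side has modulus at least $e^{10k-k/50}$.

Take $\eta=e^{-4k}$. By (\ref{eqn:pert}) and Duhamel's formula,
$$
\big\|e^{10T_\eta}N_\eta^{-1}v_x-e^{10T}v_x\big\|\ge\eta\,\alpha\,e^{10k-k/50}-O\big(k\eta^2e^{12k}\big)\ge2e^{5k}.
$$
Hence $\|e^{10T_\eta}N_\eta^{-1}v_x\|\ge e^{5k}$ for at least one of the values $\eta=0$ and $\eta=e^{-4k}$.

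The vector $N_\eta^{-1}v_x$ is a coherent state at $x$ for the new data, of norm $1+o(1)$. The old and new densities differ by a factor $1+o(1)$. For this value of $\eta$ the new data therefore satisfy
$\mathcal K_k(20,x)\ge(1-o(1))\,e^{10k}\,\Pi_k(x,x)>e^k$.
\QED

Let $(x_j)$ be a dense sequence in the disc $\{|x|\le1/10\}$. Apply Lemma \ref{lem:step} inductively at the points $x_j$, with $k_j$ increasing. For fixed $k$, the function $\mathcal K_k$ depends continuously on the data. So we may choose each $\epsilon_j$ small enough that all earlier inequalities persist in the limit. We obtain smooth data, with a geodesic on $[-4,+\infty)$, such that
$$
\mathcal K_{k_j}(20,x_j)\ge e^{k_j}\qquad(j=1,2,\ldots).
$$
By density and upper semicontinuity, $\varphi^\infty(20,\cdot)\ge1$ on the disc. In particular, $\varphi^\infty(20,0)\ne\varphi_{20}(0)$.

Jensen's inequality and (E3) also give $\varphi^\infty(20,\cdot)\ge20f$ everywhere. Hence $\varphi^\infty(20,\cdot)\ge20\,\epsilon$ on all of $\mathbb P^1$, for some $\epsilon>0$. The function $\varphi^\infty$ is bounded on $[0,20]\times\mathbb P^1$, Lipschitz in $\tau$, and zero at $\tau=0$. Suppose it were a weak solution on $[0,20]$. The comparison principle for the homogeneous Monge--Amp\`ere equation, applied to the subsolution $\epsilon\tau$, would give $\varphi^\infty(\tau,0)\ge\epsilon\tau$. But the data are $4$-admissible, so Theorem \ref{thm:heat} gives $\varphi^\infty(\tau,0)=\varphi_\tau(0)=0$ for $0<\tau<4$. This is a contradiction.
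\QED

\begin{thebibliography}{RWN}

\bibitem[BR]{br} R. R. Bahadur, R. Ranga Rao, {\em On deviations of the sample mean}, Ann. Math. Statist. \textbf{31} (1960), 1015--1027

\bibitem[BPU]{bpu} D. Borthwick, T. Paul, A. Uribe, {\em Semiclassical spectral estimates for Toeplitz operators}, Ann. Inst. Fourier (Grenoble) \textbf{48} (1998), 1189--1229

\bibitem[C]{ch} L. Charles, {\em Semi-classical properties of geometric quantization with metaplectic correction}, Comm. Math. Phys. \textbf{270} (2007), 445--480

\bibitem[CLF]{clf} L. Charles, Y. Le Floch, {\em Quantum propagation for Berezin--Toeplitz operators}, arXiv:2009.05279

\bibitem[De]{d} A. Deleporte, {\em Toeplitz operators with analytic symbols}, J. Geom. Anal. \textbf{31} (2021), 3915--3967

\bibitem[DZ]{dz} A. Deleporte, S. Zelditch, {\em Real-analytic geodesics in the Mabuchi space of K\"ahler metrics and quantization}, arXiv preprint (2022)

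\bibitem[Do]{do} S. K. Donaldson, {\em Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics}, Amer. Math. Soc. Transl. Ser. 2 \textbf{196} (1999), 13--33

\bibitem[H]{hi} N. Hitchin, {\em Flat connections and geometric quantization}, Comm. Math. Phys. \textbf{131} (1990), 347--380

\bibitem[KMN]{kmn} W. Kirwin, J. Mour\~ao, J. Nunes, {\em Complex time evolution in geometric quantization and generalized coherent state transforms}, J. Funct. Anal. \textbf{265} (2013), 1460--1493

\bibitem[MM]{mm} X. Ma, G. Marinescu, {\em Holomorphic Morse inequalities and Bergman kernels}, Progress in Mathematics \textbf{254}, Birkh\"auser, Basel, 2007

\bibitem[P]{p} R. Paoletti, {\em Equivariant asymptotics for Toeplitz operators}, arXiv preprint (2008)

\bibitem[RS]{rs} J. Ross, M. Singer, {\em Asymptotics of partial density functions for divisors}, J. Geom. Anal. \textbf{27} (2017), 1803--1854

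\bibitem[RWN]{rwn} J. Ross, D. Witt Nystr\"om, {\em The Hele-Shaw flow and moduli of holomorphic discs}, Compos. Math. \textbf{151} (2015), 2301--2328

\bibitem[RZ]{rz} Y. Rubinstein, S. Zelditch, {\em The Cauchy problem for the homogeneous Monge--Amp\`ere equation, I. Toeplitz quantization}, J. Differential Geom. \textbf{90} (2012), 303--327

\bibitem[S]{se} S. Semmes, {\em Complex Monge--Amp\`ere and symplectic manifolds}, Amer. J. Math. \textbf{114} (1992), 495--550

\bibitem[SZ]{shz} B. Shiffman, S. Zelditch, {\em Random polynomials with prescribed Newton polytope}, J. Amer. Math. Soc. \textbf{17} (2004), 49--108

\bibitem[T]{tu} G. M. Tuynman, {\em Quantization: towards a comparison between methods}, J. Math. Phys. \textbf{28} (1987), 2829--2840

\bibitem[ZZ1]{zz1} S. Zelditch, P. Zhou, {\em Interface asymptotics of partial Bergman kernels on $S^1$-symmetric K\"ahler manifolds}, J. Symplectic Geom. \textbf{17} (2019), 793--856

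\bibitem[ZZ2]{zz2} S. Zelditch, P. Zhou, {\em Central limit theorem for spectral partial Bergman kernels}, Geom. Topol. \textbf{23} (2019), 1961--2004

\end{thebibliography}
\end{document}
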